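\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{C}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{R}[Th]{Remark}

\begin{document}
\title[Short proofs of $\ell^\infty$-embeddings]{Short proofs of $\ell^\infty$-embedding theorems for filtered algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Brudnyi's $\ell^\infty$-embedding theorem from a single cofactor expansion. For even exponents we give a second short proof, free of determinants. A development of the latter removes the logarithmic factor from the application to polynomials on arbitrary compact subsets of $\mathbb R^n$.
\end{abstract}

\maketitle

\section{Main Results}

The {\em Banach--Mazur distance} $d_{BM}(E,E')$ of two real normed spaces of equal finite dimension is the infimum of $\|u\|\,\|u^{-1}\|$ over isomorphisms $u:E\to E'$.

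Throughout, $K$ is a nonempty compact Hausdorff space, and $F_0\subseteq F_1\subseteq\cdots$ are finite-dimensional spaces of real continuous functions on $K$ with $1\in F_0$ and $F_i\cdot F_j\subset F_{i+j}$. We write $n_d:=\dim F_d$ and $\|f\|_A:=\sup_A|f|$, and give $F_d$ the norm $\|\cdot\|_K$. The main theorem of \cite{Br} reads as follows.

\begin{Th}[Brudnyi]\label{t1}
Let $c\in\mathbb R$ and $\{p_d\}_{d\in\N}\subset\N$ satisfy $\ln n_{dp_d}\le c\,p_d$ for all $d$. Then for each $d\in\N$ there is an injective linear map $i_d:F_d\to\ell^\infty_{n_{dp_d}}$ with
\[
d_{BM}(F_d,i_d(F_d))\le e^c.
\]
\end{Th}

The proof in \cite{Br} describes the unit ball of $F_{dp_d}^*$ by the Hahn--Banach theorem, quotes the existence of an Auerbach basis dual to point evaluations, and interpolates $f^{p_d}$ (Landau's power trick). The simplest version known to me constructs Fekete points and their Lagrange functions directly; see \cite[Prop.~23]{BBCL} and \cite[Prop.~4.4]{AP}. A related argument of Barvinok \cite{Ba} uses John's ellipsoid and spectral sparsification.

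We give two proofs, each one paragraph long.

The first covers the whole theorem and quotes no lemma. It needs no duality, basis, unisolvent set or interpolation operator, only the expansion of one vanishing determinant, as in the maximal-volume method for matrices \cite{GT}. It keeps Fekete's extremal choice and Landau's trick. It is thus a pruning of the known argument rather than a new method, and its gain over the direct Fekete proof is small.

The second keeps the power trick but finds the points differently, by the theorems of Helly and Carath\'eodory, with no determinant and no extremal configuration. It gives the exact conclusion when $p_d$ is even, and also when $p_d$ is large in terms of $c$ (Remark \ref{r1}). It falls short for small odd $p_d$, where I have no proof simpler than the first.

The second proof selects the nodes of a positive quadrature formula. A better choice of that formula gives a distortion bound that does not involve the dimension.

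\begin{Th}\label{t2}
Let $F_{2m}=h_1F_m+\dots+h_LF_m$ for some $m\in\N$ and $h_1,\dots,h_L\in C(K)$. Then there is a set $A\subset K$ of at most $n_{4m}$ points such that
\[
\|f\|_K\le\sqrt{L+1}\,\|f\|_A,\qquad f\in F_m.
\]
\end{Th}

The passage from quadrature formulas and Christoffel functions to such inequalities is due to Bos and Vianello \cite{BV}. Maximizing a Gram determinant over measures goes back to Kiefer and Wolfowitz \cite{KW}. What appears to be new is to maximize a {\em quotient} of two Gram determinants. Neither proof of Theorem \ref{t1} uses Theorem \ref{t2}.

\section{Basic Example: Polynomials on Compact Sets}

Write $\mathcal P_d^n|_K$ for the space of restrictions to a nonempty compact set $K\subset\mathbb R^n$ of real polynomials of total degree at most $d$. Property (A) of \cite{Br}, deduced from Theorem \ref{t1}, embeds this space into $\ell^\infty_N$ with distortion less than $2.903$, where $N$ has order $(d\ln d)^n$ for fixed $n$. Theorem \ref{t2} removes the logarithm.

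\begin{C}\label{c1}
For all $d,s\in\N$ there is a set $A\subset K$ such that
\[
\operatorname{card}A\le\min\bigl\{(4sd+1)^n,\ (4sn)^n\dim\mathcal P_d^n|_K\bigr\}
\]
and
\[
\|f\|_K\le(2^n+1)^{\frac1{2s}}\,\|f\|_A,\qquad f\in\mathcal P_d^n|_K.
\]
\end{C}

Taking $s=n$ we obtain:\medskip

\noindent (A$'$) {\em The space $\mathcal P_d^n|_K$ embeds with distortion at most $\sqrt3$ into $\ell^\infty_N$ for some $N\le(2n)^{2n}\dim\mathcal P_d^n|_K$.}\medskip

\begin{R}
In the language of approximation theory, every compact subset of $\mathbb R^n$ has an {\em optimal polynomial mesh}. This was conjectured for convex bodies by Kro\'o and proved for them by Dai and Prymak \cite{DP}. Pinasco and Venuti \cite{PV} proved it for uniformly perfect subsets of $\mathbb R$. The bound for general compact sets that I found in the literature is the $O((d\ln d)^n)$ of \cite{BBCL,Br}.
\end{R}

\section{Proofs}

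Let $A=\{x_1,\dots,x_r\}\subset K$ with $r\le N$. If $\|f\|_K\le\lambda\|f\|_A$ for all $f\in F_d$, then
\[
f\mapsto(f(x_1),\dots,f(x_r),0,\dots,0)\in\ell^\infty_N
\]
is an injective contraction whose inverse has norm at most $\lambda$. So, for Theorem \ref{t1}, fix $d$ and put $p:=p_d$, $N:=n_{dp}$. Since $N^{1/p}\le e^c$, it suffices to find a set $A$ of at most $N$ points with
\begin{equation}\label{goal}
\|f\|_K^p\le N\,\|f\|_A^p,\qquad f\in F_d.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
Take a nonzero determinant $\det\bigl(f_i(x_j)^p\bigr)_{i,j=1}^r$, with $f_i\in F_d$ and $x_j\in K$, of the largest possible order $r$. Here $1\le r\le N$, because $1\in F_d$ and any $N+1$ functions $f_i^p\in F_{dp}$ are linearly dependent. Keep the $f_i$ and, by compactness, choose $x_1,\dots,x_r$ to maximize the modulus of this determinant. Now adjoin any $f_0\in F_d$ and $x_0\in K$. The resulting determinant has order $r+1$, so it vanishes. Expanding it along the row of $f_0$ gives
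\[
\sum_{j=0}^r M_j\,f_0(x_j)^p=0.
\]
The cofactor $M_j$ is, up to sign, the determinant of $f_1^p,\dots,f_r^p$ at the points $x_k$, $k\ne j$. Hence $M_0\neq0$ and $|M_j|\le|M_0|$. Therefore $|f_0(x_0)|^p\le\sum_{j=1}^r|f_0(x_j)|^p$, which gives \eqref{goal} for $A=\{x_1,\dots,x_r\}$.
\end{proof}

This completes the proof of Theorem \ref{t1} in full. The second proof uses two classical facts about $\mathbb R^{N-1}$, see \cite{DGK}.
\begin{itemize}
\item {\em Helly:} a family of compact convex sets has a common point if any $N$ of them (repetitions allowed) do.
\item {\em Carath\'eodory:} each point of the convex hull of a set is a convex combination of at most $N$ points of that set. In particular, the convex hull of a compact set is compact.
\end{itemize}
Helly's theorem enters as in the classical proof of the Minkowski--Radon bound on the asymmetry of a convex body.

\begin{proof}[Second proof of Theorem \ref{t1}, for even $p$]
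Take a basis $1,\gamma_1,\dots,\gamma_{N-1}$ of $F_{dp}$ and put $\gamma:=(\gamma_1,\dots,\gamma_{N-1})$. Each $g\in F_{dp}$ equals $\hat g\circ\gamma$ for an affine function $\hat g$ on $\mathbb R^{N-1}$. For $g\ge0$ consider the compact convex set
\[
S_g:=\{y\in\operatorname{conv}\gamma(K):\ \hat g(y)\ge\|g\|_K/N\}.
\]
If $g_1,\dots,g_N\ge0$ attain their maxima at $z_1,\dots,z_N$, then $\frac1N\sum_j\gamma(z_j)$ lies in every $S_{g_i}$. By Helly's theorem some $y$ lies in all the $S_g$. By Carath\'eodory's theorem $y\in\operatorname{conv}\gamma(A)$ for a set $A$ of at most $N$ points. Thus
\begin{equation}\label{pos}
\|g\|_K\le N\hat g(y)\le N\|g\|_A\quad\text{for all nonnegative } g\in F_{dp}.
\end{equation}
Taking $g=f^p$ gives \eqref{goal}.
\end{proof}

\begin{R}\label{r1}
The same set $A$ works for large odd $p$. We may assume $\tau:=e^c>1$, since otherwise $F_d$ consists of constants. If $\|f\|_K>\tau\|f\|_A$ for some $f\in F_d$, scale $f$ so that $\|f\|_A\le1$ and $\|f\|_K\ge\tau$. Put $k:=\lfloor p/4\rfloor$ and apply \eqref{pos} to $g=(2f^2-1)^{2k}$. This gives $(2\tau^2-1)^{2k}\le N\le\tau^{4k+3}$, so $(2-\tau^{-2})^{2k}\le\tau^3$. That is impossible once $p$ exceeds a bound depending only on $c$.
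\end{R}

The next proof uses three standard facts about positive definite matrices, see \cite{HJ}.
\begin{itemize}
\item The determinant is monotone for the semidefinite order $\preceq$.
\item The determinant is at most the product of the determinants of the diagonal blocks (Fischer's inequality).
\item If $G\succeq I$, every principal minor of $G$ is at most $\det G$ (by eigenvalue interlacing).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t2}]
Rescale the $h_k$ so that $|h_k|\le1$. Let $\mu_0$ be the uniform probability measure on a finite set to which $F_{2m}$ restricts injectively. Choose a basis $v_1=1,v_2,\dots,v_{n_m}$ of $F_m$ that is orthonormal in $L^2(\mu_0)$. From the products $h_kv_i$ extract a basis $\{h_kv_i:1\le k\le L,\ i\in J_k\}$ of $F_{2m}$. Write these two bases as column vectors $v$ and $w$. For a finite Radon measure $\mu\ge\mu_0$ set
\[
G_\mu:=\int vv^T\,d\mu,\qquad H_\mu:=\int ww^T\,d\mu,\qquad
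\Phi(\mu):=\frac{\det H_\mu}{(\det G_\mu)^{L+1}}.
\]
Then $G_\mu\succeq I$ and $H_\mu$ is positive definite.

We first show that $\Phi$ attains its maximum. The $k$th diagonal block $\bigl(\int h_k^2v_iv_j\,d\mu\bigr)_{i,j\in J_k}$ of $H_\mu$ is dominated, in the order $\preceq$, by a principal submatrix of $G_\mu$. By the three facts above, $\det H_\mu\le(\det G_\mu)^L$. Also $\mu(K)=(G_\mu)_{11}\le\det G_\mu$. Hence $\Phi(\mu)\le1/\mu(K)$, and it suffices to maximize $\Phi$ over
\[
\{\mu\ge\mu_0:\ \mu(K)\le1/\Phi(\mu_0)\}.
\]
This set contains $\mu_0$ and is weak$^*$ compact, and $\Phi$ is continuous on it. Fix a maximizer $\mu$.

Let $x\in K$ and put
\[
\alpha:=v(x)^TG_\mu^{-1}v(x)>0,\qquad \beta:=w(x)^TH_\mu^{-1}w(x).
\]
Adding $t\delta_x$ to $\mu$ is a rank-one update of both matrices, so
\[
\frac{1+t\beta}{(1+t\alpha)^{L+1}}=\frac{\Phi(\mu+t\delta_x)}{\Phi(\mu)}\le1,\qquad t\ge0.
\]
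Differentiating at $t=0$ yields
\begin{equation}\label{ratio}
\beta\le(L+1)\,\alpha.
\end{equation}

Next, form $\gamma$ as in the second proof, now from a basis of $F_{4m}$. The point $\mu(K)^{-1}\int\gamma\,d\mu$ lies in the compact convex set $\operatorname{conv}\gamma(K)$. Carath\'eodory's theorem therefore gives a positive measure $\nu$, supported on a set $A$ of at most $n_{4m}$ points, with the same integrals as $\mu$ on $F_{4m}$. The set $A$ does not depend on $x$.

The function $u:=v(x)^TG_\mu^{-1}v\in F_m$ satisfies $u(x)=\int u^2\,d\mu=\alpha$. By the Cauchy--Schwarz inequality, $g(x)^2\le\beta\int g^2\,d\mu$ for all $g\in F_{2m}$. Take $g=fu$ with $f\in F_m$. Since $f^2u^2$ and $u^2$ belong to $F_{4m}$,
\[
\alpha^2f(x)^2\le\beta\int f^2u^2\,d\nu\le\beta\,\|f\|_A^2\int u^2\,d\nu=\alpha\beta\,\|f\|_A^2.
\]
By \eqref{ratio}, $f(x)^2\le(L+1)\|f\|_A^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
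Let $F_m$ consist of the restrictions to $K$ of polynomials of degree at most $m$ in each variable. Then
\[
F_{2m}=\sum_{\varepsilon\in\{0,1\}^n}x^{m\varepsilon}F_m,
\]
so Theorem \ref{t2} applies with $L=2^n$. Take $m=sd$ and apply it to $f^s$, where $f\in\mathcal P_d^n|_K$. This gives the stated inequality, with $\operatorname{card}A\le n_{4sd}\le(4sd+1)^n$.

For the other bound put $t:=\lfloor d/n\rfloor+1>d/n$. Each exponent $a_i\le4sd$ can be written as $tb_i+r_i$ with integers $0\le b_i<4sn$ and $0\le r_i\le d/n$. Hence $F_{4sd}$ lies in the sum of the $(4sn)^n$ spaces $x^{tb}\cdot\mathcal P_d^n|_K$, and $n_{4sd}\le(4sn)^n\dim\mathcal P_d^n|_K$.
\end{proof}

\end{document}
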